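# The Taylor sign condition and existence for an incompressible liquid with free boundary

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider Euler's equations for a bounded body of incompressible liquid in vacuum, with arbitrary vorticity and no surface tension. Lindblad proved local existence for smooth data satisfying the Taylor sign condition. We show that the condition can be dropped on any part of the surface near which the data are of Gevrey class 2, and that the index 2 is optimal. We also prove the converse of Lindblad's theorem. Arbitrarily close to any smooth data violating the condition there are smooth data with no solution, even of class $C^{1,\gamma}$. The problem is then ill posed in $H^s$ for every $s>n/2+1$.

## 1. Introduction

A perfect incompressible liquid occupying a bounded domain $\mathcal D_t\subset\mathbb R^n$, $n\ge2$, moves according to
$$D_tv+\nabla p=0,\qquad \operatorname{div}v=0\quad\text{in }\mathcal D_t,\qquad D_t=\partial_t+v\cdot\nabla,\tag{1.1}$$
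$$p=0\quad\text{on }\partial\mathcal D_t,\qquad D_t\text{ is tangent to }\textstyle\bigcup_t\{t\}\times\partial\mathcal D_t.\tag{1.2}$$
By *smooth data* we mean a smooth bounded domain $\mathcal D_0$, of any topology, and a divergence free field $v_0\in C^\infty(\overline{\mathcal D}_0)$. Both $p$ and $D_tp$ vanish on the boundary, and
$$\Delta p=-\operatorname{tr}(\nabla v)^2,\qquad \Delta D_tp=2\operatorname{tr}(\nabla v)^3+4\operatorname{tr}(\nabla v\,\nabla^2p)+\Delta v\cdot\nabla p.\tag{1.3}$$
Let $N$ be the exterior unit normal and let $a=-\nabla_Np$ be the Taylor coefficient. By (1.3) the data determine $a_0=a|_{t=0}$ and $a_1=-\nabla_ND_tp|_{t=0}$. The Taylor sign condition, or physical condition, is
$$a_0>0\quad\text{on }\partial\mathcal D_0.\tag{1.4}$$

For irrotational water waves the corresponding condition is automatic, and local existence is due to Wu [W1]. For flows with vorticity, Christodoulou and Lindblad [CL] proved a priori bounds under (1.4). Lindblad [L] then proved that smooth data satisfying (1.4), on a domain diffeomorphic to a ball, have a smooth solution. Other proofs and extensions were given in [CS, SZ, ZZ]. The regularity was lowered to $H^s$, $s>n/2+1$, by Wang, Zhang, Zhao and Zheng [WZZZ] for graphs, and by Ifrim, Pineau, Tataru and Taylor [IPTT] for general bounded domains. All these results assume (1.4).

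Less is known without (1.4). There are existence theorems for analytic irrotational data [KN, SS, ABZ], and for irrotational waves whose Taylor coefficient vanishes at angled crests [W3]. The result closest to our existence theorem is that of Su [Su]. He proved well-posedness, with no sign condition, for two dimensional water waves with point vortices and globally Gevrey 2 data, and gave heuristic reasons why this index should be sharp.

In the negative direction, Ebin [E] proved discontinuous dependence on the data at a rigidly rotating disc, and Hao [H] treated a rotating cylinder. It is noted in [IPTT], and again in [H], that ill-posedness is expected whenever $a_0$ takes a negative value, but that no general proof is known.

A function is of Gevrey class $G^\sigma$ if $|\partial^\alpha f|\le C^{|\alpha|+1}|\alpha|!^\sigma$. We call $y\in\partial\mathcal D_0$ *stable* if either $a_0(y)>0$, or $a_0\ge0$ near $y$ and $a_1(y)>0$. The remaining boundary points form a compact set $\mathcal K\subset\{a_0\le0\}$. Let $x(t,\cdot):\overline{\mathcal D}_0\to\overline{\mathcal D}_t$ denote the flow map.

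**Theorem 1.1.** *Suppose that the data are smooth, and that $\partial\mathcal D_0$ and $v_0$ are of class $G^2$ near $\mathcal K$. Then (1.1)–(1.2) has a smooth solution for $0\le t\le T$, for some $T>0$. The restrictions of $x$ and $\partial_tx$ to $\partial\mathcal D_0$ are $G^2$ near $\mathcal K$, uniformly in $t$. Any two smooth solutions with this property agree for small $t$.*

If (1.4) holds then $\mathcal K$ is empty, and we recover Lindblad's theorem. The set $\mathcal K$ is also empty if $a_0\ge0$ and $a_1>0$ at the zeros of $a_0$.

We say that a solution is *of class $C^{1,\gamma}$*, $0<\gamma<1$, if $x$, $\partial_tx$ and $p\circ x$ belong to $C([0,T];C^{1,\gamma}(\overline{\mathcal D}_0))$. By Sobolev embedding and Schauder estimates, every $H^s$ solution with $s>n/2+1$ is of this class for some $\gamma$.

**Theorem 1.2.** *Suppose that the data are smooth and that $a_0(y_0)<0$ at some boundary point $y_0$.*

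*(i) Consider the harmonic functions $h\in C^\infty(\overline{\mathcal D}_0)$ in a small neighborhood of $0$. For all such $h$ outside a meagre set, the data $(\mathcal D_0,v_0+\nabla h)$ have no solution of class $C^{1,\gamma}$ on $[0,T]$, for any $\gamma,T>0$.*

*(ii) If $\partial\mathcal D_0$ and $\operatorname{curl}v_0$ are $G^2$ near $y_0$, and a solution of class $C^{1,\gamma}$ exists, then $v_0|_{\partial\mathcal D_0}$ is $G^2$ near $y_0$.*

**Corollary 1.3.** *If smooth data satisfy (1.4), then all nearby smooth data have a smooth solution. If they do not, then they are a $C^\infty$ limit of smooth data that have no solution of any class $C^{1,\gamma}$.*

Together with [IPTT], this shows that for every $s>n/2+1$ the problem is well posed in $H^s$ near given smooth data if and only if (1.4) holds.

Part (ii) shows that the index 2 in Theorem 1.1 cannot be increased. On the unit ball take
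$$v_0=(-x^2,x^1,0,\dots,0)+\varepsilon\nabla\operatorname{Re}\sum_{j\ge2}e^{-\sqrt j/\log j}(x^1+ix^2)^j.$$
For small $\varepsilon\neq0$ we have $\operatorname{tr}(\nabla v_0)^2<0$, so $a_0<0$ everywhere by Hopf's lemma. This field is in $G^\sigma$ for every $\sigma>2$, but its restriction to the equator is not in $G^2$. Hence it has no solution.

Finally, the weak condition $a_0\ge0$ is not sufficient by itself.

**Theorem 1.4.** *Let $n\ge3$ and $\Pi x=(x^2,x^3,x^1,0,\dots,0)$. For $v_0=\pm\Pi x$ we have $a_0\equiv0$ on every domain. For $v_0=-\Pi x$, every smooth bounded domain gives a smooth solution. For $v_0=\Pi x$, there are smooth domains arbitrarily close to a ball that give no smooth solution.*

We do not obtain a necessary and sufficient condition for individual data at those points of $\mathcal K$ where $a_0=0$.

Let us describe the ideas of the proofs. To highest order, a tangential derivative $W$ of $x$ satisfies $\ddot W+a|D|W=0$ on the boundary. Two time derivatives thus cost one space derivative, which explains the index 2. We first show that Gevrey bounds propagate *locally*, on shrinking balls, whatever the sign of $a$, as long as a fixed global norm is bounded. That norm is controlled by an energy in which $a$ is made positive near $\mathcal K$, and the resulting error is paid for by the local Gevrey bounds. Where $a<0$, the localized norm of $W$ is instead a convex function of time, up to lower order terms. This forces regularity on the solution and hence on the data.

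We borrow several ideas. The tangential vector fields are used as in [L]. The energy uses Alinhac's good unknown [A], in a form close to [GW]. The nested balls come from [MN], the shrinking radius from the abstract Cauchy–Kovalevskaya theorem, and the singular weight in time from weakly hyperbolic equations [O]. Deducing nonexistence from regularity goes back to Hadamard. For vortex sheets and two-fluid interfaces, regularity theorems of this kind were proved in [Le, KL, W2].

Sections 2 and 3 set up the equations and the norms. Section 4 contains the estimates for the pressure and section 5 the energy estimates. Theorem 1.1 is proved in section 6. Sections 7 and 8 prove regularity where $a$ is negative, and the remaining results are deduced in section 9.

## 2. Lagrangian coordinates and the tangential vector fields

Let $\Omega$ be a bounded domain with a smooth defining function $\psi$, positive in $\Omega$. Let $x(t,\cdot):\overline\Omega\to\overline{\mathcal D}_t$ follow the particles. From now on all quantities are functions of $(t,y)$, $y\in\Omega$. A dot denotes $\partial_t$, $v=\dot x$, and $x_0,v_0$ are the initial values. The symbols $\partial$ and $d$ refer to $y$. Put $A=(\partial x/\partial y)^{-1}$ and $\kappa=\det(\partial x/\partial y)$. The operators $\nabla_i=A_i^a\partial_a$, div, curl and $\Delta$ are the Eulerian ones.

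Our approximate solutions will be slightly compressible. For a constant $0\le\eta\le1$ we consider
$$\ddot x=-J,\quad J=\nabla p,\qquad \Delta p=(\operatorname{div}v)^2-\operatorname{tr}(\nabla v)^2-\eta/\kappa,\quad p|_{\partial\Omega}=0.\tag{2.1}$$
Thus $J$ is a function of the pair $(x,v)$. Let
$$D(f_1,\dots,f_n)=\tfrac1{n!}\epsilon_{i_1\dots i_n}\epsilon^{a_1\dots a_n}\partial_{a_1}f_1^{i_1}\cdots\partial_{a_n}f_n^{i_n}.$$
This form is symmetric, and it can be written as a divergence with any chosen argument undifferentiated. We have $\kappa=D(x,\dots,x)$ and
$$\begin{gathered}\kappa\operatorname{div}W=\partial_a(\kappa A^a_iW^i)=nD(W,x,\dots,x),\\ \kappa\big((\operatorname{div}W)^2-\operatorname{tr}(\nabla W)^2\big)=n(n-1)D(W,W,x,\dots,x).\end{gathered}\tag{2.2}$$
Hence (2.1) gives $\ddot\kappa=\eta$, and (2.1) is Euler's system when $\eta=0$ and $\operatorname{div}v_0=0$. The form $dW_i\wedge dx^i$ is the pull back of $\operatorname{curl}W$. Since $dp=J_i\,dx^i$, we have Cauchy's invariant
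$$dv_i\wedge dx^i=\omega_0,\qquad\text{independent of }t.\tag{2.3}$$

Let $S$ denote any of the fields $\partial_a\psi\,\partial_b-\partial_b\psi\,\partial_a$. They preserve $dy$, and near $\partial\Omega$ they span the tangent spaces of the level sets of $\psi$. The pressure gradient satisfies
$$dJ_i\wedge dx^i=0,\qquad nD(J,x,\dots,x)=n(n-1)D(v,v,x,\dots,x)-\eta,\qquad J\cdot Sx|_{\partial\Omega}=0.\tag{2.4}$$

For a word $I$, let $S^I$ be the corresponding product of fields and $\mathcal L_S^I$ the product of Lie derivatives. These commute with $d$, and $S$ acts on $D$ by Leibniz' rule. We write $\sum'$ for a Leibniz sum over splittings $I=I_1+\dots+I_q$ into subwords in which no $I_i$ is all of $I$, and call it a *proper sum*. For $|I|\ge1$, applying $\mathcal L^I_S$ to $dp=J_i\,dx^i$ and to $\kappa$ gives
$$S^IJ=\nabla S^Ip-J_i\nabla S^Ix^i-R_I,\qquad R_I=\sum\nolimits'S^{I_1}J_i\,\nabla S^{I_2}x^i,\tag{2.5}$$
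$$\kappa\operatorname{div}S^Ix=S^I\kappa-G_I,\qquad G_I=\sum\nolimits'D(S^{I_1}x,\dots,S^{I_n}x).\tag{2.6}$$

## 3. The norms and the estimates for products

Fix $m=n+3$, $k_0=3m$ and $k_1=5m$. For $U\subset\Omega$ let
$$\|f\|_{k,U}=\max\{\|S^If\|_{H^j(U)}:\ 0\le j\le m,\ |I|+j\le k\}.$$
We omit $U$ when $U=\Omega$, and $\|f\|$ is the $L^2$ norm. For $k\ge m$, the norm $\|f\|_{k,U}$ is equivalent, uniformly in $k$, to $\max_{|I|\le k-m}\|S^If\|_{H^m(U)}$.

We use families of sets $U^\delta$, $0\le\delta\le r$, of two kinds. The *global family* is $U^\delta=\Omega$. A *local family* is $U^\delta=\Omega\cap\{|y-y_0|<2r-\delta\}$, where $y_0\in\partial\Omega$ and $r$ is so small that these sets are uniformly Lipschitz.

Our basic assumption on $(x,v)$ is that, for some $B\ge4$,
$$\|x\|_{k_1}+\|v\|_{k_1}\le B,\qquad\kappa\ge1/B,\qquad|x(y)-x(y')|\ge|y-y'|/B.\tag{3.1}$$
Unless otherwise stated, constants $C$ depend only on $B$, $\psi$ and $r$. In particular they are independent of $k$, $\delta$ and the weights that we now define.

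**Definition 3.1.** Let $\mu_0=1$, and let the ratios $\mu_{i+1}/\mu_i\ge1$ be nondecreasing. The corresponding *weight* is
$$w_k(\delta)=i!^2\mu_i\,\delta^{-2i},\qquad i=(k-k_0)_+,\quad 0<\delta\le1,$$
and $w_k=w_k(1)$. When $\mu\equiv1$ we write $\Gamma_k(\delta)$.

For fixed $\delta$, the sequence $w_k(\delta)$ is itself a weight. Any sequence is dominated by some weight for $k>k_0$. For $k\ge k_1$, $0\le j\le m+2$ and $l\le k$ we have
$$w_{k-j}(\delta)\le C\Big(\frac{\delta^2}{\mu_1k^2}\Big)^jw_k(\delta),\qquad w_l\big((1-1/k)\delta\big)\le Cw_l(\delta).\tag{3.2}$$

We use two standard facts about iterates of $G^2$ vector fields. Suppose that $\psi$ is $G^2$ near $\overline U$. Then $f\in G^2(\overline U)$ implies $\|f\|_{k,U}\le C_f^{k+1}k!^2$, and likewise for Lie derivatives of forms. Conversely, such bounds imply that $f|_{\partial\Omega}$ is $G^2$ in the interior of $\partial\Omega\cap\overline U$. Note also that $C_f^{k+1}k!^2\le\Gamma_k(\delta)$ for all $k>k_0$ if $\delta$ is small.

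**Lemma 3.2.** *Let $U=U^\delta$ and $\Sigma'=\sum'\prod_{i=1}^q\partial^{\alpha_i}S^{I_i}f_i$, where $2\le q\le n$ and $|\alpha_i|\le1$. Let $j$ be an integer with $0\le j+|\alpha_i|\le m$ for all $i$, let $k=|I|+j\geq1$, and let $e\in\{1,2\}$. Suppose that $\|f_i\|_{l+|\alpha_i|,U}\le w_{l+e}$ for $l\le\max(k-2,2m+2)$. Then*
$$\|\Sigma'\|_{H^j(U)}\le Ck\max_i\|f_i\|_{k-1+|\alpha_i|,U}+Ck^2w_{k-2+e}.$$

*Proof.* Put $k'=k_0-e\ge2m+2$. In each term choose a factor with a longest word, of length $|I|-l$, where $1\le l\le(1-1/q)|I|$. Estimate this factor in $H^j$. The other words have lengths $l_i\le|I|/2$ with $\sum l_i=l$. Estimate those factors in $H^{m-|\alpha_i|}$, which multiplies $H^j$. Since $l_i+m\le\max(k-2,2m+2)$, they are bounded by $Cw_{l_i+m+e}$. The terms with $l=1$ give the first term of the estimate.

For $l\ge2$ the chosen factor is bounded by $Cw_{k-l+e}$. The indices of the $\mu$'s in such a term add up to at most $(k-2-k')_+$. This is clear if at most one index is positive. If $s\ge2$ of them are positive, their sum is at most $k+sm-sk'\le k-2-k'$.

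Since $\mu_i\mu_{i'}\le\mu_{i+i'}$, it remains to sum the factorials, and we may assume that $k$ is large. The sum of $\prod l_i!$ over $\sum l_i=l$ is at most $Cl!$. So the factorials contribute at most
$$C\sum_{l\ge2}\binom{|I|}{l}l!^2(k-l-k')!^2\le C\frac{k!^2}{k^{2k'}}\sum_{l=2}^{k-2}\binom kl^{-1}\le Ck^2(k-2-k')!^2.\qquad\square$$

By multilinearity, constant factors in the hypothesis carry over to the conclusion.

## 4. The estimates for the pressure

Under (3.1), the surface $x(\partial\Omega)$ is bounded in $C^{m+2}$, and composition with $x$ preserves $H^j$ for $j\le m$. The classical div–curl estimates on $x(\Omega)$, see [Sc] and [L, section 5], therefore give
$$\|W\|_{H^m}\le C\big(\|\operatorname{div}W\|_{H^{m-1}}+\|\operatorname{curl}W\|_{H^{m-1}}+\|W\|+\beta_i(W)\big)\tag{4.1}$$
for each of the three choices
$$\beta_1=\max_S\|W\cdot Sx\|_{H^{m-1/2}(\partial\Omega)},\quad\beta_2=\|W\cdot N\|_{H^{m-1/2}(\partial\Omega)},\quad\beta_3=\max_{|K|\le m}\|S^KW\|.$$

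We localize with a cutoff $\chi$ that equals $1$ on $U^\delta$, vanishes outside $U'=U^{\delta-\tau}$, and satisfies $|\partial^\alpha\chi|\le C\tau^{-|\alpha|}$ for $|\alpha|\le m$. Then
$$\|\operatorname{div}(\chi W)\|_{H^{m-1}}\le C\|\operatorname{div}W\|_{H^{m-1}(U')}+C\sum_{j=1}^m\tau^{-j}\|W\|_{H^{m-j}(U')},\tag{4.2}$$
and the same holds for the curl.

**Lemma 4.1.** *If (3.1) holds, then $\|J\|_{k_1-1}\le C$. For integers $s\ge m$,*
$$\|J\|_{H^s}\le C_s(1+\|x\|_{H^s}+\|v\|_{H^s}),\tag{4.3}$$
*where $C_s$ also depends on $\|x\|_{C^{s+2}(\partial\Omega)}$. For a smooth solution of (2.1) satisfying (3.1), the $H^m$ norms of $p,\dot p,\ddot p$ are at most $C$.*

*Proof.* Estimate (4.3) follows from the Dirichlet estimate on $x(\Omega)$ and Moser's inequalities for products and compositions. Next apply $\mathcal L_S^I$ to (2.4), and use (4.1) with $\beta_1$ and the algebra property of $H^{m-1}$ and $H^m$. Induction on $|I|$ gives $\|S^IJ\|_{H^m}\le C$ for $|I|\le k_1-1-m$.

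Finally, $\partial_a(\kappa A^a_iA^b_i\partial_bp)=n(n-1)D(v,v,x,\dots,x)-\eta$. The coefficients and their first two time derivatives are bounded in $H^{m-1}$. Differentiating once in $t$ bounds $\dot p$ in $H^m$, and hence $\dot J$ in $H^{m-1}$. Differentiating again bounds $\ddot p$. $\square$

**Proposition 4.2.** *There are $\delta_*>0$ and $C_1$, depending only on $B,\psi,r$, with the following property. Assume (3.1), let $0\le s<\delta_0\le\delta_*$, and suppose that*
$$\|x\|_{l,U^\delta}+\|v\|_{l-1,U^\delta}\le Bw_l(\delta-s),\qquad l\le k,\quad s<\delta\le\delta_0.$$
*Then $\|J\|_{l-1,U^\delta}\le C_1w_l(\delta-s)$ for the same $l$ and $\delta$.*

*Proof.* For $l\le k_1$ this is Lemma 4.1. Let $l>k_1$ and assume the conclusion for smaller indices. Put $\tau=(\delta-s)/l$ and abbreviate $w_i(\delta-s)$ to $w_i$. By (3.2) the assumed bounds hold on $U'$ with these $w_i$, up to a factor $C$.

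Apply $\mathcal L_S^I$ to (2.4), with $|I|\le l-1-m$. The terms in which the whole word falls on $x$ or $v$ are bounded by $Cw_l$. The proper sums are at most linear in $J$, and Lemma 3.2 with $e=2$ bounds them by $CC_1lw_{l-1}$. Thus
$$\|\operatorname{div}S^IJ\|_{H^{m-1}(U')}+\|\operatorname{curl}S^IJ\|_{H^{m-1}(U')}\le Cw_l+CC_1lw_{l-1}.$$
On $\partial\Omega$, the function $S^IJ\cdot Sx$ equals $G=-J\cdot S^ISx-\sum'S^{I_1}J\cdot S^{I_2}Sx$. By Lemma 3.2 with $e=1$ and (3.2),
$$\|\chi G\|_{H^m}\le C\sum_{j=0}^m\tau^{-j}(w_{l-j}+C_1lw_{l-1-j})\le Cw_l+CC_1lw_{l-1}.$$
The cutoff terms in (4.2) and the term $\|\chi S^IJ\|$ are at most $CC_1\sum_{j=1}^m\tau^{-j}w_{l-j}\le CC_1\tau w_l$. Also $lw_{l-1}\le C\delta_*w_l$. So (4.1) with $\beta_1$ gives
$$\|J\|_{l-1,U^\delta}\le(C+C\delta_*C_1)w_l.$$
Choose $C_1\ge2C$ and $C\delta_*\le1/2$. $\square$

Apart from the bound for $\|J\|_{k_1-1,U^0}$, this proof uses (2.4) only on $\overline{U^0}$.

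We now propagate the Gevrey bound
$$\|x(t)\|_{k,U^\delta}+\|v(t)\|_{k-1,U^\delta}\le B\Gamma_k(\delta-Lt)\qquad\text{for all }k\text{ and }Lt<\delta\le\delta_0.\tag{4.4}$$
For use in section 6 we allow a delay in the equation.

**Lemma 4.3.** *There is $L=L(B,\psi,r)$ such that the following holds. Let $\ddot x(t')=-J(\sigma(t'))$ for $0\le t'\le t\le1$, where $0\le\sigma(t')\le t'$, and let (3.1) hold on $[0,t]$. Suppose that $\delta_0\le\delta_*$ and that $\|x_0\|_{k,U^0}+\|v_0\|_{k,U^0}\le\Gamma_k(\delta_0)$ for $k>k_1$. If (4.4) holds at all the times $\sigma(t')$, then it holds at time $t$.*

*Proof.* Only $k>k_1$ needs proof. Put $i=k-k_0$. Proposition 4.2 gives $\|\ddot x(t')\|_{l-1,U^\delta}\le C_1\Gamma_l(\delta-Lt')$ for all $l$. Moreover,
$$\int_0^t\Gamma_k(\delta-Lt')\,dt'\le\frac{\Gamma_k(\delta-Lt)}L,\qquad\int_0^t(t-t')\Gamma_{k+1}(\delta-Lt')\,dt'\le\frac{(i+1)^2\,\Gamma_k(\delta-Lt)}{2i(2i+1)L^2}.$$
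For $L\ge1$ the left side of (4.4) is therefore at most $(2+2C_1/L)\Gamma_k(\delta-Lt)$. Take $L\ge C_1$. $\square$

## 5. The energy estimates

In this section $x$ is a smooth solution of (2.1) satisfying (3.1). Let $\nu$ be the Euclidean unit normal of $\partial\Omega$. Put $b=-\nu\cdot\partial p$ and $W^\nu=\nu_aA^a_iW^i$. Then $-W\cdot J=bW^\nu$ on $\partial\Omega$. For Euler's equations, $(b,\dot b)|_{t=0}$ is a positive multiple of $(a_0,a_1)$.

Let $0\le\zeta\le1$ be a smooth function, and assume that for some $c>0$
$$b(0)\ge0\quad\text{and}\quad\max(b(0),\dot b(0))\ge c\qquad\text{on }\partial\Omega\cap\{\zeta<1\}.\tag{5.1}$$

**Lemma 5.1.** *There are $M\le C$ and $0<T_0\le1$, with $T_0$ depending also on $c$, such that $\tilde b=b+M\zeta^2$ satisfies*
$$\zeta^2\le\tilde b,\qquad b^2\le C\tilde b,\qquad t\dot b\le\tfrac43\tilde b,\qquad0\le t\le T_0.$$

*Proof.* By Lemma 4.1, $|b|+|\dot b|+|\ddot b|\le C$. Where $\zeta=1$ it suffices to take $M$ large. Elsewhere it suffices to show that $b\ge0$ and $t\dot b\le\frac43b$ for small $t$. This is clear if $b(0)\ge c$. If $\dot b(0)\ge c$, it follows from $b\ge\dot b(0)t-Ct^2$ and $t\dot b\le\dot b(0)t+Ct^2$. $\square$

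**Lemma 5.2.** *Let $W$ and $Q$ be smooth, with $W=\dot W=0$ at $t=0$ and*
$$\ddot W+\nabla Q=f,\qquad\kappa\operatorname{div}W=\varphi,\qquad Q|_{\partial\Omega}=-W\cdot J.$$
*Then for $t\le T_0$ we have $\|W\|+\|\dot W\|\le C\int_0^t(t/t')^{2/3}\mathcal F(t')\,dt'$, where*
$$\mathcal F=\|f\|+\|\varphi\|+\|\dot\varphi\|+\|\ddot\varphi\|_{H^{-1}}+\|W\|+\|\dot W\|+\|\zeta\,\partial_tW^\nu\|_{L^2(\partial\Omega)}.$$

*Proof.* Let $V=\dot W-W\cdot\nabla v$. Then $\partial_t(A^a_iW^i)=A^a_iV^i$. Hence $\partial_tW^\nu=V^\nu$ and
$$\kappa\operatorname{div}V=\dot\varphi-\varphi\operatorname{div}v-\kappa W\cdot\nabla\operatorname{div}v.\tag{5.2}$$

Write $Q=Q_0+Q_1$, where $Q_0|_{\partial\Omega}=0$ and $\Delta Q_1=0$. We have $\Delta Q_0=\operatorname{div}f-\operatorname{div}\ddot W$. By (2.2), $\kappa\operatorname{div}\ddot W-\ddot\varphi$ is the divergence of a field bounded by $C(|W|+|\dot W|)$. Hence $\|\nabla Q_0\|\le C\mathcal F$, and so
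$$\|\dot V+\nabla Q_1\|+\|\operatorname{div}V\|\le C\mathcal F.$$

Let
$$E=\int_\Omega\kappa|V|^2dy+\int_{\partial\Omega}\kappa\tilde b\,(W^\nu)^2dS.$$
Since $Q_1$ is harmonic, $\|Q_1\|\le C\|bW^\nu\|_{L^2(\partial\Omega)}\le C\sqrt E$. Furthermore,
$$-\int_\Omega\kappa V\cdot\nabla Q_1\,dy=\int_\Omega\kappa Q_1\operatorname{div}V\,dy-\int_{\partial\Omega}\kappa bW^\nu V^\nu dS.$$
In $\dot E$ the boundary terms containing $V^\nu$ therefore cancel, except for $2M\int\kappa\zeta^2W^\nu V^\nu dS$. Lemma 5.1 now gives
$$\dot E\le\Big(\frac4{3t}+C\Big)E+C\mathcal F\sqrt E.$$
Since $E=O(t^2)$, we may integrate the resulting inequality for $t^{-2/3}\sqrt E$ from $0$. This bounds $\|V\|$ by the stated integral, which is nondecreasing in $t$. Finally, $\|W\|+\|\dot W\|\le C\sup_{t'\le t}\|V\|$. $\square$

Splitting the integral at $t/2$ shows that
$$\int_0^t(t/t')^{2/3}e^{\lambda t'}dt'\le C\lambda^{-1}e^{\lambda t},\qquad\lambda>0.\tag{5.3}$$

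Let $U$ be a finite union of sets from local families, with $\zeta$ supported in the union of the corresponding open balls. Put
$$\Lambda_k=\|x_0\|_{k+1}+\|v_0\|_{k+1}+\sup_t\big(\|x\|_{k+1,U}+\|v\|_{k+1,U}\big).$$

**Proposition 5.3.** *For $t\le T_0$, with constants depending also on $U$,*
$$\|x-x_0\|_{k_1}+\|v-v_0\|_{k_1}\le C(1+\Lambda_{k_1})t.\tag{5.4}$$
*Moreover, there is a constant $L_1$ such that, if $\delta_1\le\delta_*$ and $\Lambda_k\le w_k(\delta_1)$ for all $k>k_1$, then*
$$\|x\|_k+\|v\|_k\le Bw_k(\delta_1e^{-L_1t})\qquad\text{for all }k.\tag{5.5}$$

*Proof.* Let $k\ge k_1$. Suppose that (5.5) holds on $[0,t]$ for all indices up to $k$, and abbreviate its right side to $Bw_k$. By Proposition 4.2, $\|J\|_{l-1}\le Cw_l$ for $l\le k$.

For $1\le|I|\le k$ let $\bar x=x_0+tv_0$, $W=S^I(x-\bar x)$ and $Q=S^Ip-W\cdot J$. By (2.5) and (2.6), Lemma 5.2 applies with
$$f=R_I+J_i\nabla S^I\bar x^i-W^i\nabla J_i,\qquad\varphi=S^I\kappa(0)+tS^I\dot\kappa(0)-G_I-\kappa\operatorname{div}S^I\bar x.$$
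Lemma 3.2 with $j=0$, $e=1$ bounds $R_I$, $G_I$ and $\dot G_I$ in $L^2$ by $Ckw_k$. With $j=-1$, $e=2$ it bounds $\ddot G_I$ in $H^{-1}$ by $Ckw_k$. The terms involving the data are at most $C(kw_k+\Lambda_k)$. The last term of $\mathcal F$ is at most $C\Lambda_k$ by the trace theorem. Thus $\mathcal F\le C(kw_k+\Lambda_k)$. For the empty word we simply have $\|v-v_0\|\le Ct$.

Now let $|I|\le k-m$. Applying $\mathcal L_S^I$ to (2.4) and using Lemma 3.2 with $e=2$, we find that $\operatorname{div}S^IJ$ and $\operatorname{curl}S^IJ$ are bounded in $H^{m-1}$ by $Ckw_k$. So the divergence and the curl of $S^I(v-v_0)$, which vanish initially, have time derivatives bounded in $H^{m-1}$ by $C(kw_k+\Lambda_k)$. By (4.1) with $\beta_3$,
$$\|x-x_0\|_k+\|v-v_0\|_k\le C\int_0^t(t/t')^{2/3}(kw_k+\Lambda_k)\,dt'.\tag{5.6}$$

For $k=k_1$ our supposition follows from (3.1). Taking $w=\Gamma$, $\delta_1=\delta_*$ and $L_1=0$ gives (5.4).

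For $k>k_1$, (5.6) and (5.3) with $\lambda=2L_1(k-k_0)$ give $\|x\|_k+\|v\|_k\le(1+C/L_1)w_k$. If $L_1\ge C$, this improves (5.5) strictly. So (5.5) follows by continuity in $t$ and induction on $k$. $\square$

## 6. Existence and uniqueness

We now prove Theorem 1.1.

*The reference domain.* Choose a smooth defining function $\phi$ of $\mathcal D_0$ that is $G^2$ near $\mathcal K$. Let $\chi$ be a $G^2$ cutoff, equal to $1$ near $\mathcal K$ and supported where $\phi$ is $G^2$. Let $\psi=\chi\phi+(1-\chi)\phi'$, where $\phi'$ is a polynomial that is $C^1$ close to $\phi$ on a large ball. Then $\psi\in G^2$ defines a domain $\Omega$ in that ball. There is a smooth diffeomorphism $x_0:\overline\Omega\to\overline{\mathcal D}_0$ that is the identity near $\mathcal K$.

Cover $\mathcal K$ by finitely many balls of a small radius $r$, centered on $\mathcal K$, such that $x_0$ and $v_0$ are $G^2$ near the closures of the doubled balls. These define our local families. Let $U$ be the union of the sets $U^r$. Let $\zeta$ be supported in the balls of radius $r$ and equal to $1$ near $\mathcal K$. By compactness and the definition of $\mathcal K$, the data satisfy (5.1).

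*The approximate data.* Take a $G^2$ cutoff that equals $1$ on the doubled balls and is supported where the data are $G^2$. Use it to glue $(x_0,v_0)$ to polynomial approximations. This gives $(x_0^\varepsilon,v_0^\varepsilon)\in G^2(\overline\Omega)$, equal to $(x_0,v_0)$ on the doubled balls and converging to it in $C^\infty$.

By Hopf's lemma, the term $-\eta/\kappa$ in (2.1) increases $b(0)$ by at least a fixed multiple of $\eta$. So we can choose $\eta=\eta(\varepsilon)\to0$ such that $b^\varepsilon(0)\ge b(0)$. Since also $\dot b^\varepsilon(0)\to\dot b(0)$, condition (5.1) holds uniformly for small $\varepsilon$.

Choose $B$ and $\theta>0$, independent of $\varepsilon$, such that
$$\|x-x_0^\varepsilon\|_{k_1}+\|v-v_0^\varepsilon\|_{k_1}\le\theta\tag{6.1}$$
implies (3.1). Take $\delta_*$ and $L$ valid for the global family and all the local ones. Fix $\delta_0$ such that the data satisfy the hypothesis of Lemma 4.3 for the local families. Let $T\le\min(T_0,\delta_0/2L)$.

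*A priori bounds.* Call a smooth solution of (2.1) on $[0,t_*]$, $t_*\le T$, with the approximate data *admissible* if it satisfies (6.1), and (4.4) for each local family. For such a solution, each $\Lambda_k$ is bounded independently of $\varepsilon$ and $t_*$. Also $\Lambda_k\le C_\varepsilon^{k+1}k!^2$. Proposition 5.3 then has three consequences.

1. After decreasing $T$, independently of $\varepsilon$, (6.1) holds with $\theta/2$.
2. Each $\|x\|_k+\|v\|_k$ is bounded independently of $\varepsilon$ and $t_*$. To see this, use a weight dominating the bounds for $\Lambda_k$.
3. We have $\|x\|_k+\|v\|_k\le\Gamma_k(\delta_\varepsilon)$ for $k>k_1$, with $0<\delta_\varepsilon\le\delta_*$ independent of $t_*$. To see this, use the weight $\Gamma$.

*Continuation.* We claim that an admissible solution on $[0,t_*]$, where $0\le t_*<T$, extends admissibly to $[0,\min(T,t_*+\tau_\varepsilon)]$, with $\tau_\varepsilon>0$ independent of $t_*$. We use Tonelli's delay method. For $h>0$, continue $x$ and $\dot x$ past $t_*$ by
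$$\ddot x^h(t)=-J^h(\max(t-h,t_*)),\qquad J^h=J(x^h,\dot x^h).$$
On each successive interval of length $h$ this is an explicit integration.

We show by induction over these intervals that three bounds persist: (6.1), the local bounds (4.4), and (4.4) for the global family, with initial time $t_*$ and with $\delta_\varepsilon$ in place of $\delta_0$. Let $L\tau_\varepsilon\le\delta_\varepsilon/2$. The global bound at earlier times gives $\|\ddot x^h\|_{k_1}\le C_1\Gamma_{k_1+1}(\delta_\varepsilon/2)$. By consequence 1, (6.1) then persists if $\tau_\varepsilon$ is small. Lemma 4.3 gives the other two bounds.

The global bound controls all derivatives of $x^h|_{\partial\Omega}$. By (4.3) and Gronwall's inequality, $x^h$ is bounded in $C^2$ in time with values in every $H^s$, uniformly in $h$. A subsequence converges as $h\to0$ to a solution of (2.1) with the same bounds. It is smooth in $t$, as one sees by differentiating the equation. This proves the claim.

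*The limit.* We now have admissible solutions on $[0,T]$ for all small $\varepsilon$. By consequence 2 and (4.3) they are bounded in every $H^s$. A subsequence converges to a smooth solution of (2.1) with $\eta=0$ and the original data. This solves Euler's equations, and (4.4) gives the asserted Gevrey regularity.

*Uniqueness.* Let $x$ and $x'$ be two solutions as in the theorem. We now take $\Omega=\mathcal D_0$, so that $\kappa=1$, and let $C$ depend on both solutions. Take $\zeta\in G^2$ equal to $1$ near $\mathcal K$ and supported where both are Gevrey. Let $W=x'-x$ and $Q=p'-p-W\cdot J$. Then Lemma 5.2 applies with
$$f=-\ddot W_i\nabla W^i-W^i\nabla J_i,\qquad\varphi=-\sum_{q\ge2}\binom nqD(\underbrace{W,\dots,W}_{q},x,\dots,x).$$

Put $X(t)=\sup_{t'\le t}(\|W\|+\|\dot W\|)$. The data determine the Taylor series in $t$, so $W$ extends smoothly by zero to $t<0$. Interpolation on $[-1,t]\times\Omega$ between $L^2$ and a high norm gives $\|W\|_{C^3}^2\le CX(t)$. Hence all terms of $\mathcal F$ except the last are at most $CX$.

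By (5.2), $\|V^\nu\|_{H^{-1/2}(\partial\Omega)}\le C(\|V\|+\|\operatorname{div}V\|)\le CX$. Also $\zeta V^\nu=\zeta\partial_tW^\nu$ is uniformly $G^2$ on $\partial\Omega$, because $\nu_aA_i^a$ is a polynomial in tangential derivatives of $x$. Splitting at frequency $\lambda^2$ in local charts gives, for some $c'>0$,
$$\|\zeta V^\nu\|_{L^2(\partial\Omega)}\le C\lambda X+Ce^{-c'\lambda},\qquad\lambda\ge1.$$
By Lemma 5.2 and (5.3), the number $X_*=\sup_te^{-L_2\lambda t}X(t)$ satisfies $X_*\le CX_*/L_2+Ce^{-c'\lambda}$. Take $L_2=2C$ and let $\lambda\to\infty$. We get $X(t)=0$ for small $t$. $\square$

## 7. Smoothness where the Taylor coefficient is negative

**Proposition 7.1.** *Let $\Omega=\mathcal D_0$, let the data be smooth, and let $x$ be a solution of class $C^{1,\gamma}$. If $a_0(y_0)<0$, then near $y_0$ and for small $t\ge0$ the functions $x,v,p$ are continuous in $t$ with values in $C^\infty$, up to the boundary.*

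*Proof.* Use coordinates $z=(z',z_n)$ near $y_0$ with $z_n=\psi$, and let $\partial'$ denote derivatives in $z'$. Then $\kappa$ is a smooth function of $z$ alone. Identity (2.3) and the equation for the pressure hold in the sense of distributions. Shrinking the chart and $T$, we have $a\le-c<0$. In this proof, $C_0$ denotes constants that depend only on the chart and the $C^1$ norms of $x$ and $v$. Other constants may depend on anything except $\lambda$.

Let $P_\lambda$ be the Littlewood–Paley projections in $z'$. For $\rho>0$, let $\mathcal B^\rho$ consist of the functions $f$, bounded in $C^\gamma$, such that $\|P_\lambda(\chi f)\|=O(\lambda^{-\rho})$ uniformly on $[0,T']$, for every $T'<T$ and every cutoff $\chi$ in the chart. We will show that
$$x,\ \partial x,\ p,\ \partial p\in\mathcal B^\rho\tag{7.1}$$
implies the same statement with $\rho'=\rho+\gamma/6$. Note that (7.1) holds for $\rho=\gamma$.

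Fix $\chi$, and multiply all functions by a cutoff equal to $1$ near $\operatorname{supp}\chi$. Since the kernel of $P_\lambda$ decays rapidly, this changes the identities below, near $\operatorname{supp}\chi$, only by errors $O(\lambda^{-\infty})$.

As in [Bo], write $f=f_<+f_>$, where $f_<$ is a smooth truncation to tangential frequencies below $\lambda/10n$. For $g\in C^\gamma$ and $f\in\mathcal B^\rho$, the kernel bounds give
$$\|g_>\|_{L^\infty}\le C\lambda^{-\gamma},\qquad\|P_\lambda(gf_>)-gP_\lambda f\|\le C\lambda^{-\gamma}\|f_>\|\le C\lambda^{-\rho-\gamma}.\tag{7.2}$$
Since $P_\lambda(f_<g_<)=0$, it follows for $f,g\in\mathcal B^\rho$ that
$$\|P_\lambda(fg)-fP_\lambda g-gP_\lambda f\|\le C\lambda^{-\rho-\gamma}.\tag{7.3}$$
In particular $\mathcal B^\rho$ is an algebra, and so $J\in\mathcal B^\rho$.

Let $W=\lambda^{\rho+1}P_\lambda x$. Then $\|W\|\le C$, $\|\partial W\|\le C\lambda$ and $\|W\|_{L^2(\partial\Omega)}\le C\lambda^{1/2}$. Put
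$$Y=\int\kappa|\chi W|^2dz,\qquad Y^*(t)=\sup_{t'\le t}Y(t'),\qquad Z=\|\chi W\cdot N\|^2_{L^2(\partial\Omega)}.$$

*The divergence and the curl.* Applying (7.3) to $\kappa=D(x,\dots,x)$ gives $\|\chi\operatorname{div}W\|\le C\lambda^{1-\gamma}$. By (2.3), with the index $i$ suppressed,
$$P_\lambda\omega_0=\partial_tP_\lambda(dx_>\wedge dx_<)-P_\lambda(dx_>\wedge dv_<)+P_\lambda(dv\wedge dx_>).$$
Integrate in $t$ and use (7.2). Since the data are smooth, we get
$$\|\chi\operatorname{curl}W\|\le C_0\int_0^t\|\chi\partial W\|\,dt'+C\lambda^{1-\gamma}.$$
Pointwise, $|\partial W|\le C_0(|\operatorname{div}W|+|\operatorname{curl}W|+|\partial'W|)$. The quantities $\|\chi\partial'W\|$ and $\lambda\sqrt Y$ are comparable, with constant $C_0$, up to $O(1)$. So Gronwall's inequality gives
$$\|\chi\partial W\|\le C_0\lambda\sqrt{Y^*}+C\lambda^{1-\gamma},\qquad\|\chi\operatorname{curl}W\|\le C_0t\lambda\sqrt{Y^*}+C\lambda^{1-\gamma}.\tag{7.4}$$

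*A lower bound for $Z$.* For $u=\chi W$, (2.2) gives
$$\kappa|\nabla u|^2=\kappa\big(\tfrac12|\operatorname{curl}u|^2+(\operatorname{div}u)^2\big)-n(n-1)D(u,u,x,\dots,x).$$
The integral of the last term is a boundary integral of determinants $\det(u,\partial'u,\partial'x,\dots,\partial'x)$. Any $n$ tangent vectors are dependent, so these determinants are bounded by $C(|u\cdot N||\partial'u|+|u||\partial'u\cdot N|)$.

On $W$, the operator $\lambda^{-1}\partial'$ acts as a convolution at scale $1/\lambda$. Commuting it with $\chi N\in C^\gamma$ gives $\|\partial'u\cdot N\|_{L^2(\partial\Omega)}\le C\lambda(\sqrt Z+\lambda^{1/2-\gamma})$. So the boundary integral is at most $C\lambda^{3/2}\sqrt Z+C\lambda^{2-\gamma}$. With (7.4) we obtain
$$Y\le C_0t^2Y^*+C\lambda^{-\gamma}+C\lambda^{-1/2}\sqrt Z.\tag{7.5}$$
We take $T$ so small that $C_0T^2\le1/2$. This choice is independent of $\rho$ and $\chi$.

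*Convexity.* Let $J^\lambda$ be a mollification of $J$ in all space variables at scale $1/\lambda$. Then $|J-J^\lambda|\le C\lambda^{-\gamma}$ and $|\partial J^\lambda|\le C\lambda^{1-\gamma}$. Let $Q=\lambda^{\rho+1}P_\lambda p-W\cdot J^\lambda$, so that $\|Q\|\le C$. Applying (7.3) to $dp=J_i\,dx^i$ gives $\|\chi(\ddot W+\nabla Q)\|\le C\lambda^{1-\gamma}$. On the boundary, $Q=aW\cdot N+O(\lambda^{-\gamma}|W|)$. Integrating by parts and using $a\le-c$, we get
$$\ddot Y\ge2\int\kappa\chi^2W\cdot\ddot W\,dz\ge c'Z-C\lambda^{1-\gamma}.\tag{7.6}$$

Let $\lambda$ be large. By (7.5) and (7.6), we have $\ddot Y\ge c''\lambda^{1-2\gamma/3}$ whenever $Y=Y^*\ge\lambda^{-\gamma/3}$. Now $Y(0)=O(\lambda^{-\infty})$. Suppose that $Y$ first reaches $\lambda^{-\gamma/3}$ at a time $t_1\le T'$. Then $\dot Y(t_1)\ge0$, so $Y$ remains increasing and the lower bound for $\ddot Y$ persists. This contradicts $Y\le C$ at time $(T'+T)/2$.

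Hence $Y\le\lambda^{-\gamma/3}$ on $[0,T']$. By (7.4) and (7.3), $x,\partial x\in\mathcal B^{\rho'}$.

*The pressure.* Taylor's formula on time intervals of length $\lambda^{-1/2}$ gives
$$\|P_\lambda v\|\le C\sup_t\big(\lambda^{1/2}\|P_\lambda x\|+\lambda^{-1/2}\|P_\lambda J\|\big)\le C\lambda^{-\rho-1/2}.$$
Now $P_\lambda D(v,v,x,\dots,x)$ is $P_\lambda$ of a sum of terms with one argument $v_>$ or $x_>$, the other arguments being bounded in $C^1$. It is therefore the divergence of a field of size $O(\lambda^{-\rho-1/2})$ in $L^2$.

The coefficients $\kappa A^a_iA^b_i$ lie in $\mathcal B^{\rho'}$. By (7.3), $\partial_a(\kappa A^a_iA^b_i\partial_bP_\lambda p)$ is thus the divergence of a field of size $O(\lambda^{-\rho'})$. Test this equation with $\chi^2P_\lambda p$, and use $\|P_\lambda p\|\le C\lambda^{-\rho-1}$. This gives $p,\partial p\in\mathcal B^{\rho'}$. So (7.1) holds for all $\rho$.

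*Normal derivatives.* Let $\mathcal C^j$ be the class of functions all of whose $z'$ derivatives are continuous in $t<T$ with values in $C^j$, locally in the chart. Interpolating between the $L^2$ and $C^1$ bounds for $P_\lambda x$ and $P_\lambda v$ shows that $x,v\in\mathcal C^0$.

Let $\xi_a=\partial_nx\cdot\partial_ax$ for $a<n$. Since $\det\partial x=\kappa$, the vector $\partial_nx$ is an affine function of $\xi$, with coefficients depending smoothly on $(z,\partial'x)$. By (2.3),
$$\dot\xi_a=\omega_0(\partial_n,\partial_a)+2\partial_nx\cdot\partial_av.$$
If $x,v\in\mathcal C^j$, this is a linear ordinary differential equation for $\xi$ with coefficients in $\mathcal C^j$ and smooth data. So $\xi,\dot\xi\in\mathcal C^j$. Hence $\partial_nx,\partial_nv\in\mathcal C^j$, that is, $x,v\in\mathcal C^{j+1}$. Thus $x$ and $v$ are smooth, and so is $p$ by local elliptic regularity. $\square$

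## 8. The higher order estimates where the Taylor coefficient is negative

**Proposition 8.1.** *Let $U^\delta$ be a local family, and let (3.1) hold on $[0,T]$. Suppose that on $\overline{U^0}$ the functions $x,v,p$ are continuous in $t$ with values in $C^\infty$ and solve Euler's equations with $\kappa=1$. Suppose also that $\|J\|_{k_1-1,U^0}\le B$, and that $a\le-c_0t$ on $\partial\Omega\cap\overline{U^0}$ for some $c_0>0$. Let $w$ be a weight with $\|y\|_{k,U^0}\le w_k$ for $k>k_1$. Assume one of the following.*

*(a) $x_0=y$, and $\|\mathcal L_S^I\omega_0\|_{H^{m-1}(U^0)}\le w_{|I|+m}$ when $|I|+m>k_1$.*

*(b) $x_0=y+\partial h$ and $v_0=\Pi x_0$, where $\|\partial h\|_{H^m}\le\theta$ and $\theta=\theta(B,\psi,r)>0$ is small.*

*Then for some $C'$ and all $k$ we have $\|x_0\|_{k,U^r}+\|v_0\|_{k-1,U^r}\le C'^{\,k+1}w_k$.*

*Proof.* We will choose $\theta$ small, then $\delta_0\le\min(\theta,\delta_*,r,T/2)$, and then $R$ large. Let $\hat w\ge w$ be a weight with $\hat\mu_1\ge R$, and consider the bound
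$$\|x(t)\|_{l,U^\delta}+\|v(t)\|_{l-1,U^\delta}\le B\hat w_l(\delta),\qquad0<\delta\le\delta_0,\quad0\le t\le2\delta_0-\delta.\tag{8.1}$$
It holds for $l\le k_1$. We claim that if $k>k_1$ and (8.1) holds for $l\le k$, then it holds for $l=k$ with $B/2$ in place of $B$.

The claim implies (8.1) for all $l$. Indeed, assume (8.1) for $l<k$. Let $B'$ be the best constant for $l=k$, which is finite by smoothness. If $B'>B$, multiply $\hat w_l$ by $(B'/B)^{(l-k+1)_+}$. This is again a weight, and the claim applied to it gives $B'\le B'/2$, a contradiction. The proposition follows on taking $\hat\mu_i=R^i\mu_i$, $t=0$ and $\delta=\delta_0$.

To prove the claim, fix $\delta$ and put $\tau=\delta/k$, $t_1=2\delta_0-\delta+\tau$ and $\hat w=\hat w_k(\delta)$. Take $\chi$ and $U'$ as in (4.2). By (3.2) and Proposition 4.2, on $[0,t_1]$ we have
$$\|x\|_{k-j,U'}\le C(\tau^2/R)^j\hat w\quad(0\le j\le m),\qquad\|J\|_{k-1,U'}\le C\hat w.\tag{8.2}$$
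Taylor's formula on time intervals of length $\tau$ then gives
$$\|v\|_{k-1,U'}\le C\tau\hat w.\tag{8.3}$$

*The divergence and the curl.* Fix $I$ with $|I|=k-m$. By (2.6) and Lemma 3.2,
$$\|\operatorname{div}S^Ix\|_{H^{m-1}(U')}\le Ck\tau^2\hat w\le C\theta\hat w.$$
By (2.3),
$$\partial_t(dS^Ix\wedge dx)=\mathcal L_S^I\omega_0+2\,dS^Ix\wedge dv-\sum\nolimits'dS^{I_1}v\wedge dS^{I_2}x.$$
The right side is at most $C\hat w$ in $H^{m-1}(U')$. For the proper sum this follows from Lemma 3.2 with $e=2$ and (8.3). In case (b) we also use $\omega_0=d(\Pi x_0)\wedge dx_0$.

At $t=0$ we have $dx_0\wedge dy=0$ in both cases, and so
$$dS^Ix_0\wedge dx_0=dS^Ix_0\wedge d(x_0-y)-dx_0\wedge dS^Iy-\sum\nolimits'dS^{I_1}x_0\wedge dS^{I_2}y.$$
This is at most $C\theta\hat w$, since $w_k\le\delta^2\hat w$. As $t_1\le2\theta$, we get $\|\operatorname{curl}S^Ix\|_{H^{m-1}(U')}\le C\theta\hat w$.

*The elliptic estimates.* Let $W_K=S^KS^Ix$ and
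$$Y=\sum_{|K|\le m}\|\chi W_K\|^2,\qquad Z=\sum_{|K|\le m}\|\chi W_K\cdot N\|^2_{L^2(\partial\Omega)}.$$
By (8.2), the interior terms in which derivatives fall on $\chi$ are at most $C\tau\hat w$. Let $\phi=\chi S^Ix\cdot N$. Estimate (4.1), first with $\beta_3$ and then with $\beta_2$, gives
$$\|\chi S^Ix\|^2_{H^m}\le CY+C\theta^2\hat w^2,\qquad Y\le C\theta^2\hat w^2+C\|\phi\|_{H^{m-1}(\partial\Omega)}\|\phi\|_{H^m(\partial\Omega)}.\tag{8.4}$$
For $|K|=m-j$ with $j\ge1$, the trace inequality and (8.2) bound $W_K$ in $L^2(\partial\Omega\cap\overline{U'})$ by $C(\tau^2/R)^{j-1/2}\hat w$. Hence $\|\phi\|_{H^{m-1}}\le C\tau R^{-1/2}\hat w$ and $\|\phi\|_{H^m}\le C\sqrt Z+C\hat w$. It follows that
$$Y\le C\theta\hat w^2+C\tau R^{-1/2}\hat w\sqrt Z.\tag{8.5}$$

*Convexity.* Let $Q_K=S^KS^Ip-W_K\cdot J$, which equals $aW_K\cdot N$ on the boundary. By (2.5), (2.6) and Lemma 3.2, both $\ddot W_K+\nabla Q_K$ and $\operatorname{div}W_K$ are at most $Ck\hat w$ in $L^2(U')$. Since $Sp=J\cdot Sx$, the same lemma gives $\|Q_K\|_{L^2(U')}\le C\hat w$. Integrating by parts as in (7.6), we get
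$$\ddot Y\ge ctZ-C\tau^{-1}\hat w^2,$$
where $c>0$ depends also on $c_0$.

Let $F=Y/\hat w^2$. By this inequality and (8.5), there is a constant $C_2$ such that $0\le F\le C_2$ and
$$\ddot F\ge cR\theta^2t\tau^{-2}-C_2\tau^{-1}\qquad\text{wherever }F>C_2\theta.\tag{8.6}$$
In case (a) we also have $F(0)\le C_2\theta$. In case (b), $\dot W_K(0)=\Pi W_K(0)$, so $\dot F(0)\ge-C_2$. We compare $F$ with
$$F_1(t)=2C_2\int_t^{t_1}\big(1+\min(t'/\tau,1)\big)dt'+C_2\tau^{-2}(t-t_1+\tau)_+^2.$$
Suppose that the maximum of $F-F_1$ on $[0,t_1]$ exceeds $C_2\theta$. It is not attained at $t_1$, since $F_1(t_1)=C_2$. It is not attained at $0$, by the initial conditions and $\dot F_1(0)=-2C_2$.

Choose $R$ with $cR\theta^2\delta_0>3C_2$. Then (8.6) gives $\ddot F>\ddot F_1$ almost everywhere near the maximum point. One checks this separately for $t<\tau$, for $\tau<t<t_1-\tau$, and for $t>t_1-\tau\ge\delta_0$. Since $F_1\in C^{1,1}$, an interior maximum is impossible too.

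Hence $F\le C_2\theta+F_1\le C\theta$ for $t\le2\delta_0-\delta$. By (8.2)–(8.4), the left side of (8.1) with $l=k$ is at most $C\sqrt\theta\,\hat w$. For small $\theta$ this proves the claim. $\square$

## 9. Nonexistence

*Proof of Theorem 1.2.* Take $\Omega=\mathcal D_0$ and $x_0=y$. Suppose that a solution of class $C^{1,\gamma}$ exists. By Proposition 7.1 it is smooth near $y_0$ for a short time. Choose a small local family at $y_0$, and a cutoff $\chi$ that equals $1$ near $\overline{U^0}$ and is supported in the smooth region. For small $T$, the map $y+\chi(x-y)$ satisfies (3.1) for some $B$. So Proposition 8.1(a) applies with any weight that dominates the norms of $y$ and $\omega_0$.

For (ii), take $\psi$ of class $G^2$ near $y_0$, and take $w_k=\Gamma_k(\delta)$ with $\delta$ small. The conclusion of Proposition 8.1 says that $v_0|_{\partial\Omega}$ is $G^2$ near $y_0$.

For (i), all the fields $v_0+\nabla h$ have the same vorticity. So a single weight $w$ serves for all of them. The inequality $a_0(y_0)<0$ persists for small $h$. If such data have a solution, then for some integer $j$ the function $h$ lies in the closed set
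$$\mathcal E_j=\{h:\ \|v_0+\nabla h\|_{k-1,\,\Omega\cap\{|y-y_0|<1/j\}}\le j^{k+1}w_k\ \text{ for all }k\}.$$

Suppose that $\mathcal E_j$ had an interior point in the Fréchet space of smooth harmonic functions. Taking differences, each of these seminorms of $\nabla h$ would then be bounded by a multiple of one fixed norm $\|h\|_{C^l(\overline\Omega)}$. For large $k$ this is false, as the harmonic extensions of $\chi\cos\lambda z_1$ show when $\lambda\to\infty$. So $\bigcup_j\mathcal E_j$ is meagre. $\square$

*Proof of Corollary 1.3.* Condition (1.4) is open, so the first statement follows from Theorem 1.1.

Suppose that $a_0(y_0)\le0$. By (1.3), $a_0(y_0)=q(v_0)$ for a quadratic form $q$. For the rotation $u=(-x^2,x^1,0,\dots,0)$ we have $\Delta p=2$, so $q(u)<0$ by Hopf's lemma. Hence
$$q(v_0+\varepsilon u)+q(v_0-\varepsilon u)=2q(v_0)+2\varepsilon^2q(u)<0.$$
Thus Theorem 1.2(i) applies to one of the fields $v_0\pm\varepsilon u$, and Baire's theorem completes the proof. $\square$

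*Proof of Theorem 1.4.* We have $\operatorname{tr}\Pi=\operatorname{tr}\Pi^2=0$ and $\operatorname{tr}\Pi^3=3$. For $v_0=\pm\Pi x$, (1.3) gives $p=0$ and $\Delta D_tp=\pm6$ at $t=0$. So $a_0\equiv0$ and $\mp a_1>0$. For the minus sign, $\mathcal K$ is empty and Theorem 1.1 applies.

For the plus sign, let $\Omega$ be the unit ball. Let $h_0\in C^\infty(\partial\Omega)$ be small and not $G^2$ near some point $y_0$. By the implicit function theorem and Schauder theory, the problem
$$\det(\delta_{ab}+\partial_a\partial_bh)=1,\qquad h|_{\partial\Omega}=h_0,$$
has a smooth solution that is small in $C^{k_1+2}$. Let $x_0=y+\partial h$ and $\mathcal D_0=x_0(\Omega)$.

Suppose that a smooth solution existed. For a short time it would satisfy $a\le-c_0t$ and the bounds required in Proposition 8.1, with $B$ independent of the small function $h_0$. Case (b), with $w_k=\Gamma_k(\delta)$, would then show that $\partial h|_{\partial\Omega}$ is $G^2$ near $y_0$. The same would hold for $h_0$, which is a contradiction. $\square$
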